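\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{definition*}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sm}{\smallsetminus}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tb}{tb}

\begin{document}

\title[Topologically but not smoothly split surface links]{Surface links in the 4--sphere that are topologically but not smoothly split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a link of surfaces in the standard 4--sphere can be topologically split without being smoothly split. There is a smooth link $F\cup U$ in which $U$ is an unknotted 2--sphere that bounds a locally flat 3--ball in the complement of $F$, but no smooth one. Using Bing doubling and covering links, we then obtain for every $n$ infinitely many exotic copies of the split union of $F$ with an $n$--component unlink. None of them is smoothly split, although all of their proper sublinks are standard.
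\end{abstract}

\maketitle

\section{Introduction}

We construct links of closed surfaces in $S^4$ that can be pulled apart topologically but not smoothly. Throughout, a \emph{surface link} is a closed, smooth, 2--dimensional submanifold of the standard $S^4$. It need not be connected or orientable.

\begin{definition*}
Let $J_1$ and $J_2$ be disjoint surface links.
\begin{enumerate}[a)]
\item $J_1$ is \emph{smoothly split from} $J_2$ if it lies in the interior of a smoothly embedded 4--ball that misses $J_2$. It is \emph{topologically split from} $J_2$ if the same holds with a locally flat 4--ball.
\item A surface link is \emph{smoothly} (or \emph{topologically}) \emph{split} if it is the union of two nonempty sublinks, one of which is smoothly (or topologically) split from the other.
\end{enumerate}
\end{definition*}

Each side of a smooth 3--sphere in $S^4$ has interior diffeomorphic to $\R^4$ \cite{Mazur}. Hence being smoothly split is the same as being separated by a smooth 3--sphere, and the Schoenflies problem plays no role.

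Is a topologically split surface link in $S^4$ smoothly split? Exotic surfaces in $S^4$, such as those of Finashin--Kreck--Viro \cite{FKV} and Miyazawa \cite{Miyazawa}, do not answer this question. They give exotic links by split union, but those links are smoothly split. The exotic Brunnian links in $B^4$ of Hayden--Kjuchukova--Krishna--Miller--Powell--Sunukjian \cite{HKKMPS} have non-split boundary, so they are split in neither category.

The closest results take place in larger 4--manifolds. Hoffman--Sunukjian \cite{HS} and Torres \cite{Torres} found tori and spheres that are topologically but not smoothly unknotted, and Bais--Benyahia--Malech--Torres \cite{BBMT} found exotic 2--links with topologically unknotted components. Ray--Ruberman \cite{RR} found spheres in the boundary of a 4--manifold that bound locally flat balls but no smooth ones. Nersisyan \cite{Nersisyan} recently constructed links of Mazur manifolds that are topologically but not smoothly split in connected sums of copies of $\mathbb{CP}^2$. All of these use the second homology or the boundary of the ambient manifold. To our knowledge, no surface link in $S^4$ was known to distinguish the two kinds of splitting.

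\begin{theorem}\label{thm:sphere}
There are a surface link $F\subseteq S^4$ and a smoothly unknotted 2--sphere $U\subseteq S^4\sm F$ such that $U$ bounds a locally flat 3--ball in $S^4\sm F$, but bounds no smooth 3--ball there. The link $F\cup U$ is topologically split and is not smoothly split.
\end{theorem}

We outline the proof. Take $U$ to be the boundary of a punctured 3--torus in $S^4$, and surround this punctured torus with Casson towers. By Freedman's work, $U$ is then topologically split from everything outside the towers. The towers can be chosen so that the resulting region also embeds in a closed 4--manifold $X$ in which surgery on $U$ gives a symplectic manifold. It follows that $U$ does not lie in a smooth ball in $X$. Finally, we express $X$ as a branched cover of $S^4$ whose branch set $F$ misses a topological ball around $U$. A smooth ball containing $U$ and missing $F$ would lift to $X$, which is impossible.

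The last step is the delicate one, because a cover has many sheets and we control only one of them. Here we use the central idea of \cite{HKKMPS}, which in turn builds on work of Cha--Kim \cite{ChaKim}. Either component of the Bing double of a disk is trivial by itself, so a sheet that sees only one component can be discarded. We Bing double the cocores of the top handles of the towers before branching, and all the unwanted sheets then fit inside a collar.

The other ingredients also have precedents. Detecting a knotted sphere by surgering it is the method of \cite{Torres}. Attaching Casson towers symplectically is due to Gompf \cite{Gompf}. Realizing 2--handles by branched covers goes back to Montesinos \cite{Montesinos}, and we close up our cover using a theorem of Piergallini--Zuddas \cite{PZ}.

\subsection{Brunnian behavior and infinite families}
A second use of Bing doubling, now combined with covering links, gives many more examples. In these examples the failure to split disappears when any one component is removed. We write $F\sqcup O_n$ for the split union of $F$ with the $n$--component unlink of 2--spheres.

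\begin{theorem}\label{thm:family}
The link $F$ in Theorem~\ref{thm:sphere} can be chosen so that, for every $n\geq 1$, there is an infinite family of links $F\cup O$, with $O$ an $n$--component unlink of 2--spheres, having the following properties.
\begin{enumerate}[(i)]
\item Each $F\cup O$ is topologically isotopic to $F\sqcup O_n$.
\item Every proper sublink of $F\cup O$ is smoothly isotopic to the corresponding sublink of $F\sqcup O_n$.
\item No $F\cup O$ is smoothly split.
\item No diffeomorphism of $S^4$ carries one member of the family to another.
\end{enumerate}
\end{theorem}

\subsection{Open problems}
Our construction does not control the topology of $F$, which may be disconnected and nonorientable. This leaves the following questions.
\begin{enumerate}
\item Can $F$ be taken to be connected and orientable? Can it be a 2--sphere?
\item Can $F$ be taken to be an unlink? This would give an exotic unlink whose proper sublinks are all smoothly trivial.
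\end{enumerate}

\subsection{Organization}
Section~\ref{sec:background} recalls Casson towers, Bing doubles of disks, and the symplectic facts that we need. Section~\ref{sec:covers} constructs branched covers of $S^4$ with one prescribed sheet. Section~\ref{sec:sphere} constructs $U$ and $F$. Section~\ref{sec:more} introduces covering links and completes the proofs of Theorems~\ref{thm:sphere} and~\ref{thm:family}.

\subsection{Conventions}
\begin{itemize}
\item Manifolds and maps are smooth unless we say otherwise, and corners are rounded without comment. All 4--manifolds are oriented.
\item $\nu Y$ is a closed tubular neighborhood of $Y$, and $I=[-1,1]$.
\item A 2--handle is $D^2\times D^2\subseteq\C^2$, with coordinates $(z,w)$, attached along $D^2\times\partial D^2$. Its \emph{cocore} is $D^2\times\{0\}$ and its \emph{belt region} is $\partial D^2\times D^2$.
\item We use freely that homotopic embeddings of a graph in a 4--manifold are isotopic.
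\end{itemize}

\section{Background on doubling and handles}\label{sec:background}

\subsection{Refining a 2--handle}
We use two substitutes for a 2--handle. Each is attached along a framed circle, and each has a collection of disjoint framed circles, called \emph{tips}, in the rest of its boundary.

The first is a \emph{kinky handle} with $k\geq1$ positive kinks. This is a 2--handle with $k$ positive self-plumbings, and it has $k$ tips \cite{Casson}, \cite[\S9.3]{GS}.

The second is a \emph{genus $k$ handle}. This is $\Sigma\times I\times I$, attached along $\partial\Sigma\times I\times I$, where $\Sigma$ is a surface of genus $k\geq 1$ with one boundary component. Let $\alpha_1,\beta_1,\dots,\alpha_k,\beta_k$ be a standard system of curves on $\Sigma$. The $2k$ tips are the curves $\alpha_i\times\{1\}\times\{0\}$ and $\beta_i\times\{-1\}\times\{0\}$, with the framings given by $\Sigma$.

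In both cases, attaching 2--handles to all the tips produces an ordinary 2--handle with the same framed attaching circle. Read backwards, this says that any 2--handle $h$ can be \emph{refined}: it decomposes as a kinky handle, or as a genus $k$ handle, together with 2--handles on the tips. The belt regions of the new 2--handles lie in the belt region of $h$. Their cocores are obtained from $k$ parallel copies of the cocore of $h$, by Whitehead doubling in the first case and by Bing doubling in the second.

The following property of Bing doubled disks is a form of \cite[\S2]{HKKMPS}.

\begin{lemma}\label{lem:bing}
Refine a 2--handle $h$ using a genus $k$ handle. Then each of the $2k$ new cocores, considered by itself, is parallel in $h$ to a disk in the belt region of $h$.
\end{lemma}

\begin{proof}
Attach 3--dimensional 2--handles to $\Sigma\times I$ along the curves $\alpha_i\times\{1\}$ and $\beta_i\times\{-1\}$. The result is $D^2\times I$, and its product with $I$ is the refinement of $h$. If we omit the handle on $\alpha_i$, we obtain $D^2\times I$ with a 1--handle attached to $D^2\times\{1\}$, and the omitted handle cancels this 1--handle. So the cocore arc of the omitted handle is parallel into $D^2\times\{1\}$. Similarly, the cocore arc for $\beta_i$ is parallel into $D^2\times\{-1\}$. Taking the product with $I$ proves the lemma.
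\end{proof}

A \emph{Casson tower of height one} is a kinky handle. A tower of height $m+1$ is obtained from a tower of height $m$ by attaching a kinky handle to each tip of its top stage. We use Cha and Powell's sharpening of Freedman's theorem \cite{Freedman}.

\begin{theorem}[{\cite[Theorem~A]{CP}}]\label{thm:tower}
A Casson tower of height four contains a locally flat embedded disk with the same framed boundary as the tower.
\end{theorem}

The disk has a normal bundle \cite[\S9.3]{FQ}. Thus the tower contains a topological 2--handle attached along the same framed circle.

\subsection{Symplectic handles}
A compact symplectic 4--manifold $(P,\omega)$ is \emph{weakly convex} if $\partial P$, which may be disconnected, has a positive contact structure on which $\omega$ is positive. This property is preserved by attaching 1--handles. It is also preserved by attaching 2--handles along Legendrian knots with framing one less than the contact framing \cite{Weinstein,EH}.

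\begin{lemma}\label{lem:symplectic}
Let $P$ be weakly convex, and let $L\subseteq\partial P$ be a framed link. For all sufficiently large $k$, each of the following operations yields a manifold that admits a weakly convex symplectic form:
\begin{enumerate}[(a)]
\item attaching a kinky handle with $k$ positive kinks to each component of $L$;
\item attaching a genus $k$ handle to each component of $L$;
\item attaching a 2--handle to each component of $L$, with the framing lowered by $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $L$ Legendrian by a small isotopy. For a component $\ell$, let $\tb(\ell)$ be its contact framing, measured against the given framing. Stabilization lowers $\tb(\ell)$ by any desired amount. This proves (c).

Each handle in (a) and (b) is diffeomorphic to a 1--handlebody. Attaching it along $\ell$ amounts to taking the boundary sum with this 1--handlebody, and then attaching a 2--handle along $\ell\#\ell'$ with framing zero. Here $\ell'$ is a null-homologous knot in the boundary of the 1--handlebody. In both cases $\ell'$ has a Legendrian representative with $\tb(\ell')=2k-1$; see \cite[\S3]{Gompf} and \cite[\S11.2]{GS}. (These representatives give the standard Stein structures on neighborhoods of a sphere with $k$ positive double points, and of a genus $k$ surface, of square $2k-2$.)

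So $\ell\#\ell'$ has a Legendrian representative with $\tb=\tb(\ell)+2k$. For large $k$ we can stabilize it to have $\tb=1$, and then the required 2--handle is a symplectic handle.
\end{proof}

\begin{theorem}[\cite{Eliashberg,Etnyre}]\label{thm:cap}
A connected weakly convex symplectic 4--manifold with connected boundary embeds symplectically in a closed connected symplectic 4--manifold.
\end{theorem}

Our only gauge-theoretic obstruction is the following consequence of Taubes's theorem. The covering argument is that of \cite{KMT}.

\begin{lemma}\label{lem:taubes}
If $X$ is a closed connected 4--manifold, then $X\#(S^1\times S^3)$ is not symplectic.
\end{lemma}

\begin{proof}
Suppose that it is. Then $b^+(X)\geq1$, and the double cover $X\#X\#(S^1\times S^3)$ is symplectic with $b^+\geq2$. This cover therefore has a nonzero Seiberg--Witten invariant \cite{Taubes}. But it is a connected sum of two manifolds with $b^+>0$, so all its Seiberg--Witten invariants vanish \cite[\S2.4]{GS}.
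\end{proof}

\section{Branched covers with a prescribed sheet}\label{sec:covers}

A branched covering is \emph{simple} if the monodromy of every meridian of the branch set is a transposition. A simple covering of $S^3$ branched over a link is \emph{ribbon fillable} if it extends to a simple covering of $B^4$ branched over a ribbon surface, which need not be orientable. We need the relative form of the representation theorem of Piergallini and Zuddas. It is stated in \cite{PZ} in the PL category, and as noted there it also holds smoothly.

\begin{theorem}[{\cite[\S1]{PZ}}]\label{thm:PZ}
Let $N$ be a compact connected oriented 4--manifold with connected nonempty boundary. Every ribbon fillable simple branched covering $\partial N\to S^3$ of degree $d\geq5$ extends to a simple $d$--fold covering $N\to B^4$ branched over a properly embedded surface.
\end{theorem}

We now fix the setting for this section. Let $G\subseteq S^4$ be a connected 4--dimensional 1--handlebody, and suppose that
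\[
S^4\sm\Int G=W\cup h_1\cup\dots\cup h_r,
\]
where $W$ is connected and the $h_i$ are disjoint 2--handles attached to $W$. For $k\geq1$, let $W(k)$ be the result of attaching 2--handles to $W$ along the same circles, with all framings lowered by $k$.

\begin{proposition}\label{prop:sheet}
Suppose that $r\geq4$, and that the cocore of each $h_i$, considered by itself, is boundary parallel in $S^4\sm\Int G$. Let $W(k)$ be embedded in a closed connected 4--manifold $X$. Let $\Omega\subseteq S^4$ be a simply connected open set containing $G\cup h_1\cup\dots\cup h_r$.

Then there are a surface link $F\subseteq\Omega$ and a covering $p\colon X\to S^4$ branched over $F$, such that the restriction of $p$ to the copy of $W\sm\Omega$ in $X$ is the inclusion $W\sm\Omega\subseteq S^4$.
\end{proposition}

\begin{proof}
We divide the proof into four steps.

\smallskip
\noindent\emph{Step 1: a cover of one handle.}
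Choose coordinates $(z,w)$ on $h_i$ compatible with the orientation of $S^4$. Let
\[
C_i=\{(z,w)\in h_i : z=(2w)^{2k}\}.
\]
This is a properly embedded disk that misses the attaching region $\{|w|=1\}$. The double cover of $h_i$ branched over $C_i$ is
\[
\wt h_i=\{(w,y)\in D^2\times\C : |y^2+(2w)^{2k}|\leq1\},\qquad (w,y)\longmapsto\big(y^2+(2w)^{2k},\,w\big).
\]
The attaching region lifts to two solid tori $V_i^{\pm}\subseteq\partial D^2\times\C$, parametrized by
\[
y=\pm\sqrt{-1}\,(2w)^k\big(1-z(2w)^{-2k}\big)^{1/2},\qquad |w|=1,\quad |z|\leq1 .
\]

Choose a large disk $D\subseteq\C$ so that $\wt h_i$ lies in the 4--ball $H_i=D^2\times D$. The core of $V_i^+$ is an unknot in $\partial H_i$, and it bounds the disk $\{y=\sqrt{-1}\,(2w)^k\}$. Along this core, $\partial y/\partial z=1/(2y)$ has winding number $-k$. So the lifted framing has self-intersection $-k$ on that disk. Gluing $H_i$ to $W$ along $V_i^+$ is therefore the attachment of a 2--handle with the framing of $h_i$ lowered by $k$. We identify
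\[
W(k)=W\cup H_1\cup\dots\cup H_r .
\]
The solid tori $V_i^-$ then lie in $\partial W(k)$.

\smallskip
\noindent\emph{Step 2: a cover of $S^4\sm\Int G$ that embeds in $X$.}
Take $r+1$ copies of $W$, labeled $0,\dots,r$. Over $h_i$, attach $\wt h_i$ to copy $0$ along $V_i^+$ and to copy $i$ along $V_i^-$, and attach a copy of $h_i$ to each of the other copies of $W$. This defines a simple covering
\[
q\colon Z\to S^4\sm\Int G
\]
of degree $r+1\geq5$, branched over $C_1\cup\dots\cup C_r$. We have
\[
Z=W\cup\bigcup_{i=1}^r\big(\wt h_i\cup_{V_i^-}E_i\big),\qquad\text{where } E_i=W\cup\bigcup_{j\neq i}h_j .
\]

The manifold $E_i$ is the exterior in $S^4\sm\Int G$ of the single cocore of $h_i$. This cocore is boundary parallel, so it can be capped off by a disk in $G$ to form an unknotted 2--sphere in $S^4$. The exterior of that sphere is $B^3\times S^1$. It contains $E_i$, and $E_i$ meets its boundary in the attaching region of $h_i$, which is the product of a hemisphere of $\partial B^3$ with $S^1$. Hence $E_i$ embeds in $V_i^-\times[0,1]$ by a map that is the identity on $V_i^-=V_i^-\times\{0\}$.

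Place the products $V_i^-\times[0,1]$ in an exterior collar of $W(k)$ in $X$. Together with the inclusions $\wt h_i\subseteq H_i$, this gives an embedding $Z\subseteq X$ that extends the given embedding of $W$.

\smallskip
\noindent\emph{Step 3: passing to a ball.}
The handlebody $G$ is a regular neighborhood of a graph in the simply connected open set $\Omega$. This graph is isotopic in $\Omega$ to a standard graph in a small ball. So there are disjoint disks in $\Omega\sm\Int G$ whose neighborhoods are 2--handles cancelling the 1--handles of $G$. We arrange that their boundaries miss the belt regions of the $h_i$, and that the disks are transverse to the $C_i$. They are allowed to intersect $W$ and the $h_i$.

The union of $G$ with thin neighborhoods of these disks is a smooth 4--ball $B\subseteq\Omega$, with $\partial B$ transverse to the $C_i$. Put
\[
Z'=q^{-1}(S^4\sm\Int B)\subseteq X,\qquad N=X\sm\Int Z'.
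\]

The sphere $\partial B$ contains the belt regions of all the $h_i$. It also contains a connected subset of $W\cap\partial G$ that is adjacent to each of them. Starting from a base point in this subset, we find for each $i$ a meridian of $\partial C_i$ whose monodromy is the transposition $(0\ i)$. These transpositions act transitively, so $\partial Z'=q^{-1}(\partial B)$ is connected. Since $X$ is connected, so is $N$.

\smallskip
\noindent\emph{Step 4: closing up.}
We claim that $q\colon\partial Z'\to\partial B$ is ribbon fillable. The covering is trivialized over $W$, and over $h_i$ it is nontrivial only on the two sheets $0$ and $i$. So over $\partial B$ it can be described as follows. Cut along compact surfaces $S_i\subseteq\partial B\cap h_i$ with $\partial S_i=\partial B\cap C_i$, and reglue by $(0\ i)$ across $S_i$. The surfaces $S_i$ may be nonorientable. They are disjoint because the $h_i$ are.

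A closed component of some $S_i$ separates $\partial B$. We can remove it by relabeling the sheets on one side, after which every remaining component is still labeled by a transposition. Now push the interiors of the remaining surfaces into $B^4$. They form a ribbon surface, and cutting and regluing along the disjoint traces of the pushes extends the covering over $B^4$. This proves the claim.

By Theorem~\ref{thm:PZ}, the covering $\partial N\to\partial B$ extends to a covering $N\to B$ branched over an embedded surface. Its union with $q|_{Z'}$ is the required map $p\colon X\to S^4$. The branch set $F$ is a closed embedded surface contained in $B\cup h_1\cup\dots\cup h_r\subseteq\Omega$. Finally, $W\sm\Omega$ misses $B$, so on its copy in sheet $0$ the map $p$ agrees with $q$, which is the inclusion.
\end{proof}

\section{A sphere that is topologically but not smoothly split}\label{sec:sphere}

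The goal of this section is the following statement.

\begin{proposition}\label{prop:base}
There are a surface link $F$, a smoothly unknotted 2--sphere $U\subseteq S^4\sm F$, and a locally flat 4--ball $\mathcal B\subseteq S^4\sm F$ with the following properties.
\begin{enumerate}[(i)]
\item $U$ lies in $\Int\mathcal B$ and bounds a locally flat 3--ball there.
\item $U$ is not smoothly split from $F$.
\end{enumerate}
\end{proposition}

\subsection{The sphere}
Let $A_-$ be a tubular neighborhood of the standard torus in $S^4$, let $A_+$ be its exterior, and separate them by a collar:
\[
S^4=A_-\cup(T^3\times I)\cup A_+ .
\]
The manifold $A_-$ is built from a 0--handle, two 1--handles and one 2--handle. The manifold $A_+$ is built from a 0--handle, one 1--handle and two 2--handles \cite[\S6.2]{GS}.

Choose concentric 3--balls $b\subseteq\Int b'\subseteq T^3$. After an isotopy of the handle decompositions, we may assume that $b'\times\{\pm1\}$ lies in the boundary of the 0--handle of $A_\pm$, away from the other handles. Define
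\[
U=\partial b'\times\{0\},\qquad W_0=(T^3\sm\Int b)\times I .
\]
The sphere $U$ lies in $\Int W_0$. It is unknotted in $S^4$, since it bounds $b'\times\{0\}$.

Let $G$ be the union of $b\times I$ with the 0-- and 1--handles of $A_-$ and $A_+$. This is a connected 1--handlebody. Turning the three 2--handles upside down, we see that
\begin{equation}\label{eq:three}
S^4\sm\Int G=W_0\cup(\text{three 2--handles}).
\end{equation}
These handles are attached along a framed link $L\subseteq T^3\times\partial I$ that misses $b'\times\partial I$.

\begin{lemma}\label{lem:graph}
There is a smooth 4--ball $B_0\subseteq S^4\sm G$ in whose interior $U$ bounds a smooth 3--ball.
\end{lemma}

\begin{proof}
The sphere $U$ also bounds $(T^3\sm\Int b')\times\{0\}$, which misses $G$. So every loop in $G$ has linking number zero with $U$. Since $\pi_1(S^4\sm U)\cong\Z$, the core graph of $G$ is null-homotopic in $S^4\sm U$. Hence $G$ can be isotoped, in the complement of $U$, into a small ball far from $b'\times\{0\}$. Take a 4--ball neighborhood of $b'\times\{0\}$ and reverse the isotopy.
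\end{proof}

\subsection{The towers}
Give $T^3\times I$ the symplectic form $dx\wedge dy+dt\wedge dz$, where $x,y,z\in\R/2\pi\Z$ and $t\in I$. We choose the coordinates on $T^3$ so that this form induces the orientation of $S^4$. For small $\varepsilon>0$, the two plane fields
\[
\ker\big(dz+\varepsilon(\cos z\,dx\pm\sin z\,dy)\big)
\]
are contact structures inducing opposite orientations of $T^3$, and $dx\wedge dy$ is nondegenerate on both. Placing the appropriate one on each boundary component shows that $T^3\times I$ is weakly convex.

Apply Lemma~\ref{lem:symplectic}(a) four times, first to $L$ and then each time to the tips just created. This attaches a Casson tower of height four to each component of $L$. Next apply Lemma~\ref{lem:symplectic}(b) to the top tips. Call the resulting weakly convex manifold $P$, and put
\[
W=P\sm(\Int b\times I).
\]

Now perform the corresponding five rounds of refinement on the three 2--handles in \eqref{eq:three}. This identifies $W$ with a submanifold of $S^4$ containing $W_0$, and gives
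\[
S^4\sm\Int G=W\cup h_1\cup\dots\cup h_r .
\]
The $h_i$ are the 2--handles on the tips of the genus handles, so $r\geq6$. By Lemma~\ref{lem:bing}, the cocore of each $h_i$ is by itself boundary parallel in $S^4\sm\Int G$.

\begin{lemma}\label{lem:topball}
There is a locally flat 4--ball $\mathcal B\subseteq\Int W$ in whose interior $U$ bounds a locally flat 3--ball.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:tower}, the three towers contain topological 2--handles attached to $W_0$ along the framed link $L$. By \eqref{eq:three}, the union of $W_0$ with these handles is homeomorphic to $S^4\sm\Int G$. So there is a topological embedding
\[
\psi\colon S^4\sm\Int G\to W
\]
that is the identity near $U$. Take $\mathcal B=\psi(B_0)$, with $B_0$ as in Lemma~\ref{lem:graph}.
\end{proof}

\subsection{The closed manifold}

\begin{lemma}\label{lem:closed}
For some $k\geq 1$, the manifold $W(k)$ embeds in a closed connected 4--manifold $X$ in such a way that surgery on $U\subseteq X$ yields a symplectic manifold.
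\end{lemma}

\begin{proof}
By Lemma~\ref{lem:symplectic}(c), for large $k$ we can attach 2--handles to $P$ along the attaching circles of the $h_i$, with framings lowered by $k$, and remain weakly convex. The result is $W(k)\cup(b\times I)$, which has two boundary components. Join them by a 1--handle attached along $b\times\partial I$. By Theorem~\ref{thm:cap}, the resulting manifold embeds in a closed connected symplectic manifold $X'$.

The union of $b\times I$ with the new 1--handle is a copy of $S^1\times B^3$ in $X'$ that meets $W(k)$ only along its boundary. Let $X$ be obtained from $X'$ by replacing this copy with $D^2\times S^2$. Then $W(k)\subseteq X$. The sphere $U$ is parallel to $\partial b\times\{0\}$, so it is isotopic in $X$ to $\{0\}\times S^2\subseteq D^2\times S^2$. Surgery on $U$ therefore recovers $X'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
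Let $\Omega=S^4\sm\mathcal B$. This open set is simply connected by van Kampen's theorem. It contains $G$ and all the $h_i$, because $\mathcal B\subseteq\Int W$. Apply Proposition~\ref{prop:sheet} to the embedding in Lemma~\ref{lem:closed}. We obtain a surface link $F\subseteq\Omega$ and a covering $p\colon X\to S^4$ branched over $F$. This covering maps the copy $\wt U\subseteq X$ of $U$ diffeomorphically to $U$. Statement (i) is Lemma~\ref{lem:topball}.

For (ii), suppose that $U$ lies in the interior of a smooth 4--ball $B_1$ that misses $F$. Since $U$ is unknotted in $S^4$, and the complement of $B_1$ is a ball, $U$ is unknotted in $B_1$. The covering $p$ is unbranched over $B_1$, and hence trivial there. So $\wt U$ is an unknotted sphere in a smooth ball in $X$. Surgery on $\wt U$ then yields $X\#(S^1\times S^3)$. This manifold is symplectic by Lemma~\ref{lem:closed}, contradicting Lemma~\ref{lem:taubes}.
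\end{proof}

\section{Links with more components}\label{sec:more}

From now on we replace $F$ by a minimal sublink from which $U$ is not smoothly split. Proposition~\ref{prop:base} still holds, and in addition:
\begin{equation}\label{eq:minimal}
U\text{ is smoothly split from every proper sublink of }F.
\end{equation}
Choose $\nu U\subseteq\Int\mathcal B$, and identify $S^4\sm\Int\nu U$ with $S^1\times B^3$. We regard $F$ as a subset of $S^1\times B^3$. By Proposition~\ref{prop:base}, $F$ does not lie in any smooth 4--ball in $S^1\times B^3$. On the other hand, every loop on $F$ is null-homotopic in $S^1\times B^3$, since $F$ misses $\mathcal B$.

\subsection{Satellites and Bing doubles}
The complement of the unlink $O_n$ has free fundamental group, generated by meridians $x_1,\dots,x_n$.

\begin{definition}
Let $v$ be a word in $x_1,\dots,x_n$, and let $c\subseteq S^4\sm O_n$ be an embedded circle representing $v$. Identify $\nu c$ with $S^1\times B^3$, so that it contains a copy of $F$. We write $J(v)$ for the union of this copy of $F$ with $O_n$.
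\end{definition}

The circle $c$ is determined up to isotopy by $v$, but it has two framings. We allow either one in the lemmas below.

Since $c$ is unknotted in $S^4$, one of its framings identifies the complement of $\nu c$ with $\nu U$. With this \emph{standard} framing, $J(v)=F\cup O$, where $O\subseteq\nu U$ is an unlink in $S^4$. For $v=[x_1,x_2]$, the link $O$ is the Bing double of $U$. The iterated Bing doubles correspond to the words
\[
v_1=x_1,\qquad v_{n+1}(x_1,\dots,x_{n+1})=v_n\big([x_1,x_2],x_3,\dots,x_{n+1}\big).
\]
Note that $v_n$ becomes trivial when any one variable is set equal to $1$. The links in Theorem~\ref{thm:family} will be chosen from among the $J(v_n^{\,j})$ with $j\geq1$.

\subsection{Covering links}
Let $S$ be a smoothly unknotted sphere component of a surface link $J$. The $k$--fold cyclic cover of $S^4$ branched over $S$ is again $S^4$. A \emph{$k$--fold covering link} of $J$ is a sublink of the preimage of $J$ in such a cover. The next lemma is the analogue, for closed surfaces, of the covering calculations in \cite{ChaKim} and \cite[\S6]{HKKMPS}.

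\begin{lemma}\label{lem:cover}
Let $n,j\geq1$.
\begin{enumerate}[(a)]
\item Every link $J(v_{n+1}^{\,j})$ has a 2--fold covering link of the form $J(v_n^{\,j})$.
\item Every link $J(x_1^{\,j})$ has a $j$--fold covering link of the form $J(x_1)$. It consists of the branch sphere and one lift of each component of $F$.
\end{enumerate}
In each case, if the unlink is smoothly split from $F$ in the original link, then the same holds in the covering link.
\end{lemma}

\begin{proof}
For (a), branch over the component of $O_{n+1}$ with meridian $x_2$. The other components lift to an unlink with meridians $x_i'$ and $x_i''$ for $i\neq2$. These meridians are the lifts of $x_i$ and of $x_2x_ix_2^{-1}$, respectively. The circle $c$ has linking number zero with the branch sphere, so it has two lifts. Since $[x_1,x_2]=x_1\cdot x_2x_1^{-1}x_2^{-1}$, one lift $c'$ represents
\[
v_n\big(x_1'(x_1'')^{-1},x_3',\dots,x_{n+1}'\big)^j .
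\]
Keep the copy of $F$ in $\nu c'$, together with the $n$ spheres with meridians $x_i'$, and discard everything else. In the complement of these spheres, $c'$ represents $v_n(x_1',x_3',\dots,x_{n+1}')^j$. So the covering link is of the form $J(v_n^{\,j})$.

For (b), branch over $O_1$. The circle $c$ has $j$ lifts, each homotopic to a meridian of the branch sphere. Keep the branch sphere and the copy of $F$ around one of these lifts.

For the last statement, suppose that $F$ lies in a smooth ball missing the unlink. This ball lifts to disjoint balls, which contain all lifts of $F$ and miss the preimage of the unlink. Joining them along arcs gives a single such ball.
\end{proof}

\begin{lemma}\label{lem:nonsplit}
In any link $J(v_n^{\,j})$, the unlink is not smoothly split from $F$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cover}, it suffices to treat $J(x_1)$. For either framing, the exterior of $O_1$ is the union of $\nu c=S^1\times B^3$ with a collar. If $O_1$ were smoothly split from $F$, then $F$ would lie in a smooth ball in $S^1\times B^3$, and it does not.
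\end{proof}

To tell the links apart, we measure how far the failure to split persists in cyclic covers.

\begin{definition}
Let $J$ be a surface link. Consider a smoothly unknotted sphere component $S$ such that all loops on $J\sm S$ have linking number zero with $S$. In the $k$--fold cyclic cover branched over $S$, choose one lift of each component of $J\sm S$. Let $\kappa(J)$ be the supremum of those $k$ for which, for some such $S$ and some choice of lifts, the branch sphere is not smoothly split from the chosen lifts. If there is no such $k$, put $\kappa(J)=0$.
\end{definition}

The number $\kappa(J)$ is invariant under diffeomorphisms of $S^4$.

\begin{lemma}\label{lem:kappa}
For every surface link $J$, the number $\kappa(J)$ is finite. Moreover, $\kappa(J(x_1^{\,j}))\geq j$.
\end{lemma}

\begin{proof}
There are finitely many choices of $S$, so fix one, and identify its exterior with $(\R/\Z)\times B^3$. Each of the $m$ components of $J\sm S$ lifts to a compact subset of $\R\times B^3$. So there is a number $\ell$ such that each lift projects to an interval of length at most $\ell$.

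If $k>m\ell$, then any choice of one lift of each component to $(\R/k\Z)\times B^3$ misses some slice $\{t\}\times B^3$. The chosen lifts then lie in a smooth ball that misses the branch sphere. Hence $\kappa(J)$ is finite.

The second statement follows from Lemma~\ref{lem:cover}(b) and Lemma~\ref{lem:nonsplit}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Fix $n$, and consider the links $J(v_n^{\,j})=F\cup O$ with the standard framing.

(i) The unlink $O$ lies in $\nu U\subseteq\Int\mathcal B$. By the annulus theorem \cite{FQ}, a topological isotopy supported in $S^4\sm F$ carries $\mathcal B$ to a small smooth ball. The image of $O$ is a topologically trivial link in this ball, since $O$ is an unlink in $S^4$. So $F\cup O$ is topologically isotopic to $F\sqcup O_n$.

(ii) It suffices to delete one component. If we delete a component of $F$, then $U$ is smoothly split from the rest of $F$ by \eqref{eq:minimal}. Hence so is $O\subseteq\nu U$. If we delete a component of $O$, then $c$ becomes null-homotopic in the complement of the remaining spheres. So $\nu c$, and with it $F$, lies in a smooth ball that misses them. In both cases the remaining spheres form an unlink that is smoothly split from the remaining part of $F$, as required.

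(iii) Suppose that $F\cup O$ is the smoothly split union of two nonempty sublinks. Both are proper sublinks. By (ii), each is in turn the smoothly split union of its part in $F$ and its part in $O$. It follows that $O$ is smoothly split from $F$, contradicting Lemma~\ref{lem:nonsplit}.

(iv) Given a link $J$, only finitely many links can be obtained from it by passing $n-1$ times to a 2--fold covering link. Let $\kappa_n(J)$ be the largest value of $\kappa$ on these links. This number is a diffeomorphism invariant, and it is finite by Lemma~\ref{lem:kappa}. By Lemma~\ref{lem:cover}(a) and Lemma~\ref{lem:kappa},
\[
\kappa_n\big(J(v_n^{\,j})\big)\geq j .
\]
So $\kappa_n$ takes infinitely many values on the links $J(v_n^{\,j})$. Choosing one link for each value gives the required family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
By Proposition~\ref{prop:base}, $U$ bounds a locally flat 3--ball in $\mathcal B\subseteq S^4\sm F$, and $F\cup U$ is topologically split. If $U$ bounded a smooth 3--ball in $S^4\sm F$, a neighborhood of that ball would smoothly split $U$ from $F$, contrary to the same proposition. Finally, $F\cup U$ is the link $J(x_1)$ with the standard framing, and the proof of Theorem~\ref{thm:family}(iii) shows that it is not smoothly split.
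\end{proof}

\end{document}
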